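\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\smallskip}

\newtheorem{theo}{Theorem}
\newtheorem{remark}[theo]{Remark}
\newtheorem{lemme}[theo]{Lemma}

\title{On the Einstein relation in random media: failure under random
deformations and validity under logarithmic mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a reversible, uniformly elliptic diffusion in a stationary ergodic
medium, subjected to a small constant force. The Einstein relation states that
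its mobility equals its homogenized diffusivity. It is known for media with a
finite range of dependence.

We first show that the relation is false for general ergodic media, in every
dimension $d\geq 2$. The counterexamples are smooth, volume preserving random
deformations of a homogeneous medium, with arbitrarily small contrast. Their
mixing coefficient at scale $r$ can be as small as $C/\log r$.

We next prove that the relation holds, for the upper and lower asymptotic
velocities, as soon as this coefficient is $O((\log r)^{-\kappa})$ with
$\kappa>d$. For media built from a Poisson process of inclusions, we find the
exact condition: the size of the inclusions must have a finite moment of order
$d$.
\end{abstract}

\section{Introduction}

Two macroscopic coefficients can be attached to a particle diffusing in a
heterogeneous medium. The diffusivity describes its spreading at equilibrium.
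The mobility describes the velocity it acquires under a weak force. The Einstein
relation~\cite{einstein} asserts that they coincide. The difficulty is that the
mobility involves two limits: time goes to infinity first, and the force is sent
to zero afterwards.

We work here with the diffusion $X$ in $\RR^d$ generated by
\begin{equation}
\label{eq:gen}
\mathcal L^\lambda u=\frac{1}{m(x,\omega)}\Big(\dive\big[A(x,\omega)\nabla u\big]
+\lambda\, e\cdot A(x,\omega)\nabla u\Big),
\end{equation}
where the matrix $A$ and the scalar $m$ are stationary, ergodic and uniformly
elliptic, $e$ is a unit vector, and $\lambda\geq0$ is the intensity of the force.
For $\lambda=0$, the process behaves at large scales as a Brownian motion with
covariance $2D$, where $D$ is given by homogenization theory. The question is
whether, for $\lambda$ small, $X_t/t$ is equal to $\lambda De+o(\lambda)$ at
large times.

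Lebowitz and Rost~\cite{LR} showed in great generality that the answer is
positive on the time scale $\lambda^{-2}$. For the true order of limits, the
relation was proved by Gantert, Mathieu and Piatnitski~\cite{GMP} when the medium
has a finite range of dependence, the existence of the velocity being due to
Shen~\cite{shen}. Steady states are studied under the same assumption
in~\cite{MP}. Independent random conductances are treated in~\cite{GGN}, balanced
walks in~\cite{guo}, and environments that mix in time in~\cite{KO}. For
one-dimensional conductances, ergodicity is enough~\cite{LD}. The relation is
commonly expected to hold for reversible dynamics that satisfy a central limit
theorem (see the introduction of~\cite{GGN}). To our knowledge, its validity
for~\eqref{eq:gen} in a general ergodic medium has remained open when $d\geq2$.

\medskip

Our first purpose is to show that it fails. We borrow the approach of Legoll and
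Thomines~\cite{LT} to the randomly deformed media of Blanc, Le Bris and
Lions~\cite{BLL1,BLL2}. The medium is the image of a simple one by a random
diffeomorphism $\phi$ with stationary gradient. Computations are carried out in
the reference configuration, and are brought back using the fact that $\phi$ is
asymptotically linear. In~\cite{LT}, the gap between $\phi$ and its linear part
only produces error terms. We observe that a force turns this gap into a leading
order effect. In the reference configuration, the particle feels the potential
$\lambda e\cdot\phi(y)$. A displacement $\phi(y)-y$ that is sublinear but
unbounded leaves $D$ unchanged, and yet it creates arbitrarily high barriers,
however small $\lambda$ is. This yields a medium in which the velocity exists
and has the wrong value (Theorem~\ref{th:layer}), and a mixing medium in which
the relation fails too (Theorem~\ref{th:plates}).

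\medskip

We then ask how much decorrelation restores the relation. A logarithmic rate of
mixing turns out to be enough (Theorem~\ref{th:mix}). For Poisson media, we
obtain a moment condition that exactly complements the counterexample
(Theorem~\ref{th:poisson}). The proofs do not use the regeneration times
of~\cite{shen,GMP}. They start from a compactness argument on a fixed cube, based
on the convergence of fluxes, as in the proof of the second main result
of~\cite{LT}.

Some other ideas should be credited. The role of the length $1/\lambda$, and of
estimates at that scale which are uniform in the medium, comes
from~\cite{LR,GMP}. Theorem~\ref{th:layer} uses the zero speed phenomenon of
Solomon~\cite{solomon}. Rare and long structures are used to steer a
non-reversible walk in~\cite{BZZ}. Recursions in which a bad box must contain
two distant bad boxes are classical, see e.g.~\cite{gouere,BHT}.

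\medskip

The setting is described in Section~\ref{sec:setting} and the results are stated
in Section~\ref{sec:main}. The counterexamples are built in
Section~\ref{sec:counter}, with the help of two lemmas proved in
Section~\ref{sec:tech}. Section~\ref{sec:valid} contains the proofs of the
positive results.

\section{The Einstein relation in a random medium}
\label{sec:setting}

Let $(\Omega,\mathcal F,\PP)$ be a probability space with an ergodic, measure
preserving action $(\tau_y)_{y\in\RR^d}$. A field $F$ is {\em stationary} if
$F(x+y,\omega)=F(x,\tau_y\omega)$. We write $\EE$ for the average over the
medium, and $P_x$, $E_x$ for the law of the diffusion started at $x$ in a fixed
medium. We write $\bP$, $\bE$ for the law of the diffusion started at $0$,
averaged over the medium. The canonical basis of $\RR^d$ is $(e_1,\dots,e_d)$.

\subsection{Mathematical setting and homogenization result}

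A {\em medium} is a stationary pair $(A,m)$, smooth in $x$ with bounded
derivatives of all orders, such that $A$ is symmetric and, for some
$\Lambda\geq1$,
\begin{equation}
\label{eq:ell}
\Lambda^{-1}\Id\leq A\leq\Lambda\,\Id,\qquad \Lambda^{-1}\leq m\leq\Lambda .
\end{equation}
The diffusion generated by~\eqref{eq:gen} is reversible with respect to
$m\,\exp(\lambda e\cdot x)\,dx$. Up to normalization, this is the model
of~\cite{GMP}, without the finite range assumption.

Let $A^\star$ be the homogenized matrix of $A$, and let $D=A^\star/\EE(m)$. We use
two classical facts~\cite{PV,JKO,MT}. First, for $\lambda=0$, the process
$\eps X_{t/\eps^2}$ converges in law under $\bP$ to a Brownian motion with
covariance $2D$. Second, for almost every $\omega$ and any bounded open set $V$,
if $v^\lambda\rightharpoonup v$ in $H^1(V)$ as $\lambda\to0$ and if
$\dive[A(\cdot/\lambda)\nabla v^\lambda]$ is bounded in $L^2(V)$, then
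\begin{equation}
\label{eq:flux}
A(\cdot/\lambda)\nabla v^\lambda\rightharpoonup A^\star\nabla v
\quad\text{weakly in }L^2(V).
\end{equation}

In a general medium, $X_t/t$ is not known to converge. We therefore set
\begin{equation}
\label{eq:Delta}
\Delta(\lambda)=\limsup_{t\to\infty}\ \bE\left|\frac{X_t}{\lambda t}-De\right| ,
\end{equation}
and we say that {\em the Einstein relation holds} (in the direction $e$) if
$\Delta(\lambda)\to0$ as $\lambda\to0$. Whenever $X_t/t$ converges in probability
to a constant $v(\lambda)$, Fatou's lemma gives
$|v(\lambda)/\lambda-De|\leq\Delta(\lambda)$. We then recover the usual statement
$v'(0)=De$.

We quantify dependence in two ways. The {\em mixing coefficient} is
\[
\alpha(r)=\sup\big|\PP(\mathcal A\cap\mathcal A')-\PP(\mathcal A)\PP(\mathcal A')\big| ,
\]
where $\mathcal A$ and $\mathcal A'$ are events determined by the restrictions of
$(A,m)$ to two cubes of side $r$, parallel to the axes, at distance at least $r$
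from each other.

Next, let $\nu$ be a finite measure on $[1,\infty)$. Consider a Poisson process of
points $(y,R,\theta)\in\RR^d\times[1,\infty)\times[0,1]$ with intensity
$dy\,\nu(dR)\,d\theta$. A medium is {\em of Poisson type with radius law $\nu$}
if $(A,m)(x)$ is a fixed measurable function of the collection of all
$(y-x,R,\theta)$ with $|y-x|<R$. Each point is thus an inclusion, with a mark
$\theta$, that can modify the medium only inside the ball $B(y,R)$. For any
Poisson process $\Pi$ with intensity $\mu$ and any $F\geq0$, we have the Mecke
formula~\cite[Theorem~4.1]{LP}:
\begin{equation}
\label{eq:mecke}
\EE\sum_{\xi\in\Pi}F(\xi,\Pi)=\int\EE\,F(\xi,\Pi\cup\{\xi\})\,\mu(d\xi).
\end{equation}

\subsection{Randomly deformed media}

We use the convention $[\nabla\phi]_{ij}=\partial_j\phi_i$. Let
$\phi(\cdot,\omega)$ be a smooth diffeomorphism of $\RR^d$, whose derivatives of
each order $\geq1$ are bounded, such that
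\begin{equation}
\label{eq:phi}
\det\nabla\phi=1,\qquad|\nabla\phi-\Id|\leq\tfrac12,\qquad
\phi(x,\omega)-x\ \text{ is stationary}.
\end{equation}
The associated {\em deformed medium} is
\begin{equation}
\label{eq:defA}
A=\big(\nabla\phi\,\nabla\phi^T\big)\circ\phi^{-1},\qquad m=1 .
\end{equation}
In~\cite{BLL1,LT}, the coefficient is simply composed with $\phi^{-1}$. Here we
transport it as a tensor, so that the reference operator is the Laplacian.

\begin{lemme}
\label{lem:def}
The pair~\eqref{eq:defA} is a medium, and $D=\Id$. Almost surely,
$\phi(y)-y=o(|y|)$ at infinity. In addition, $X=\phi(Y)$, where $B$ is a standard
Brownian motion and
\begin{equation}
\label{eq:sde}
dY_t=\lambda\,\nabla\phi(Y_t)^Te\,dt+\sqrt2\,dB_t,\qquad Y_0=\phi^{-1}(0).
\end{equation}
\end{lemme}

\begin{proof}
We have $\phi(x+y,\omega)=y+\phi(x,\tau_y\omega)$, so $A$ is stationary. The
change of variables $x=\phi(y)$ preserves the volume, and gives
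\[
\int A\nabla u\cdot\nabla u\ \exp(\lambda e\cdot x)\,dx
=\int|\nabla(u\circ\phi)|^2\exp(\lambda e\cdot\phi(y))\,dy .
\]
Hence $Y=\phi^{-1}(X)$ is generated by the Laplacian plus the drift
$\lambda\nabla(e\cdot\phi)$, which is~\eqref{eq:sde}.

We next argue as in~\cite[Lemme~2.1]{BLL1}. The maps $\eps\phi(\cdot/\eps)$ are
equi-Lipschitz, and their gradients converge weakly to $\EE\nabla\phi$ by the
ergodic theorem. They thus converge to $y\mapsto(\EE\nabla\phi)y$, locally
uniformly and almost surely. Since $\eps\phi(y/\eps)-y$ has the law of
$\eps\phi(0)$, the limit is the identity. This proves the sublinearity. For
$\lambda=0$, we have $Y=Y_0+\sqrt2B$, and therefore $D=\Id$.
\end{proof}

Note that the drift in~\eqref{eq:sde} is bounded by $2\lambda$.

\section{Main results}
\label{sec:main}

\subsection{Failure of the Einstein relation}

Let $d\geq2$, and let $\eta>0$ be small enough, in terms of $d$ only. We consider
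the set of directions
\[
\mathcal E_\eta=\{e:\ |e|=1,\ \ e\cdot e_1\geq1/2,\ \ 0<e\cdot e_2\leq\eta/4\},
\]
which has non-empty interior in the sphere. Recall that $De=e$ in any deformed
medium. The following two theorems are proved in Section~\ref{sec:counter}.

\begin{theo}
\label{th:layer}
There is a deformed medium with $|A-\Id|\leq C\eta$ such that, for any
$e\in\mathcal E_\eta$ and any $\lambda>0$,
\[
\lim_{t\to\infty}\frac{X_t}{t}=\lambda\big(e-(e\cdot e_2)\,e_2\big)
\qquad\bP\text{-almost surely.}
\]
The mobility thus exists, and differs from the diffusivity.
\end{theo}

That medium is layered, hence not mixing. The next result shows that this is not
the cause of the failure.

\begin{theo}
\label{th:plates}
Assume that $\int R^d\,\nu(dR)=\infty$. There is a deformed medium, of Poisson
type with radius law $\nu$ and with $|A-\Id|\leq C\eta$, such that, for any
$e\in\mathcal E_\eta$ and any $\lambda>0$,
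\begin{equation}
\label{eq:blocked}
\frac{(X_t\cdot e_2)_+}{t}\ \underset{t\to\infty}{\longrightarrow}\ 0
\qquad\text{in $\bP$-probability.}
\end{equation}
In particular, $\Delta(\lambda)\geq e\cdot e_2>0$ for all $\lambda>0$. For a
suitable $\nu$, this medium satisfies $\alpha(r)\leq C/\log r$ for all $r\geq2$.
\end{theo}

In both cases the particle remains ballistic, since the drift in~\eqref{eq:sde}
is within $C\eta\lambda$ of $\lambda e$. It is deflected rather than stopped.

\subsection{Validity of the Einstein relation}

The next two theorems hold for any $d\geq1$ and any unit vector $e$. They are
proved in Section~\ref{sec:valid}.

\begin{theo}
\label{th:mix}
Consider a medium such that $\alpha(r)\leq C_0(\log r)^{-\kappa}$ for all
$r\geq2$, with $\kappa>d$. Then the Einstein relation holds.
\end{theo}

\begin{theo}
\label{th:poisson}
Assume that $\int R^d\,\nu(dR)<\infty$. Then the Einstein relation holds in every
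medium of Poisson type with radius law $\nu$.
\end{theo}

For $d\geq2$, Theorems~\ref{th:plates} and~\ref{th:poisson} together show that
the relation holds in all media of Poisson type with radius law $\nu$ {\em if and
only if} $\nu$ has a finite moment of order $d$. Combined with the law of large
numbers of~\cite{shen}, Theorem~\ref{th:mix} also gives a new proof of the
relation obtained in~\cite{GMP}.

\begin{remark}
Three points are left open. We do not prove that $X_t/t$ converges for fixed
$\lambda$ in Theorems~\ref{th:plates}, \ref{th:mix} and~\ref{th:poisson}. The
critical mixing rate is logarithmic, but we only locate its exponent in $[1,d]$.
Finally, our counterexamples are matrix valued, and we do not treat scalar ones.
\end{remark}

\section{Construction of the counterexamples}
\label{sec:counter}

We fix $e\in\mathcal E_\eta$ and $\lambda>0$, and we set $b=e\cdot e_2$. The media
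themselves will not depend on $e$ or $\lambda$. We call $x_2$ the {\em height} of
$x$, and we denote by $\widehat x\in\RR^{d-1}$ its other coordinates.

Choose $g\in C_c^\infty(0,1)$ with $g=0$ on $(0,1/4]$ and $g''\leq-1$ on
$[1/2,3/4]$. Our building block is the shear of a layer of thickness $w\geq1$:
\begin{equation}
\label{eq:shear}
x\mapsto x+\eta\,w\,g'(x_2/w)\,e_1 .
\end{equation}
Where $\phi$ has this form, the vertical drift in~\eqref{eq:sde} is
$\lambda\big(b+\eta\,(e\cdot e_1)\,g''(x_2/w)\big)$. Since $b\leq\eta/4$, it is
\begin{equation}
\label{eq:well}
\text{equal to $\lambda b$ for $0\leq x_2\leq\frac w4$,}\qquad
\text{at most $-\lambda b$ for $\frac w2\leq x_2\leq\frac{3w}4$.}
\end{equation}

\subsection{Proof of Theorem~\ref{th:layer}}

Let $(h_i)_{i\in\ZZ}$ be a stationary renewal process on $\RR$ whose gaps $w_i$
have the density $2w^{-3}$ on $[1,\infty)$. Set
$U(h)=\eta\,w_i\,g'((h-h_i)/w_i)$ on $[h_i,h_{i+1}]$, and
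$\phi(x)=x+U(x_2)e_1$. Then~\eqref{eq:phi} holds, and $|A-\Id|\leq C\eta$.

For $i\neq2$, the coordinate $Y\cdot e_i$ is a Brownian motion with drift
$\lambda e\cdot e_i$. The height $\zeta=Y\cdot e_2$ starts at $0$ and solves
\[
d\zeta_t=\lambda\Psi'(\zeta_t)\,dt+\sqrt2\,d(B_t\cdot e_2),
\qquad\Psi(h)=bh+(e\cdot e_1)\,U(h).
\]
Since $U(h)=o(|h|)$, we have $\zeta_t\to+\infty$. Let $T_n$ be the hitting time
of $n$. The renewal process is mixing, so the sequence $(T_{n+1}-T_n)_{n\geq0}$
is stationary and ergodic under $\bP$. Its mean is
\[
\EE\int_0^1\int_{-\infty}^h\exp\big(\lambda(\Psi(s)-\Psi(h))\big)\,ds\,dh .
\]
Suppose that $h$ lies in a layer of thickness $w$, at a relative position in
$[5/8,3/4]$. Restricting $s$ to the relative positions $[1/2,9/16]$ and
using~\eqref{eq:well}, we see that the inner integral is at least
$\frac w{16}\exp(\lambda bw/16)$. The gaps have no exponential moment, so the
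mean is infinite. By the ergodic theorem $T_n/n\to\infty$, whence
$\zeta_t/t\to0$. Thus $Y_t/t\to\lambda(e-be_2)$, and the same holds for
$X=\phi(Y)$ by Lemma~\ref{lem:def}. \qed

\subsection{A medium made of sheared plates}
\label{sec:plates}

We now replace the layers by thin plates of all sizes. For $k\geq1$, let
$L_k=2^k$ and $w_k=2^{k/2}$. The {\em plate of level $k$ located at $y$} is the
open box
\[
P=\{x:\ |\widehat x-\widehat y|_\infty<L_k,\ \ 0<x_2-y_2<w_k\}.
\]
Fix $\chi\in C_c^\infty((-1,1)^{d-1})$ equal to $1$ on $[-3/4,3/4]^{d-1}$, and set
\[
H(x)=\eta\,w_k^2\ g\Big(\frac{x_2-y_2}{w_k}\Big)\,
\chi\Big(\frac{\widehat x-\widehat y}{L_k}\Big).
\]
Let $\phi_P$ be the time one map of the divergence free field
$\partial_2H\,e_1-\partial_1H\,e_2$. It preserves the volume, it is the identity
outside a compact subset of $P$, and $|\nabla\phi_P-\Id|\leq C\eta$. Its higher
derivatives are bounded uniformly in $k$. It moves points by at most
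$C\eta w_k\leq L_k/4$. On the set $|\widehat x-\widehat y|_\infty\leq L_k/2$, it
therefore coincides with the shear~\eqref{eq:shear}, translated by $y$.

Set
\[
p_k=\min\Big(1,\ L_k^d\,\nu\big([4dL_k,8dL_k)\big)\Big).
\]
The assumption on $\nu$ means that $\sum_kp_k=\infty$. Among the Poisson points
with $R\in[4dL_k,8dL_k)$, we use the mark $\theta$ to select a Poisson process of
intensity $p_kL_k^{-d}\,dy$, and we put a plate of level $k$ at each selected
point. Since $\sum_kw_k/L_k<\infty$, a bounded set almost surely meets finitely
many plates.

A plate is {\em active} if it meets no other plate of the same or a higher level.
Active plates are disjoint. We define $\phi=\phi_P$ on each active plate $P$, and
$\phi(x)=x$ elsewhere. Then~\eqref{eq:phi} holds and $|A-\Id|\leq C\eta$. The value
$A(x)$ depends only on the plates that contain $x$, and on the plates of equal or
higher level that meet those. Such a plate, of level $j$ and located at $y$,
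satisfies $|x-y|_\infty\leq3L_j$. The medium is thus of Poisson type with radius
law $\nu$.

To a plate $P$ of level $j$ located at $y$, we attach a cube and an interval of
heights:
\[
N(P)=y+(-4L_j,4L_j)^d,\qquad J(P)=(y_2-2w_j,\ y_2+w_j).
\]
Adding $P$ to a configuration changes $\phi$ only in $P$ and in the plates of
level at most $j$ that meet $P$. All of these are contained in $N(P)$.

We need two lemmas, whose proofs are given in Section~\ref{sec:tech}. The first
says that a large plate captures a particle arriving from below. Let
$S_k=L_k/(32\lambda)$.

\begin{lemme}
\label{lem:trap}
For any $K\geq1$, there exist $c>0$ and $k_1\geq K$ with the following property.
Consider any configuration with an active plate $P$ of level $k\geq k_1$, located
at $y$. Start the equation~\eqref{eq:sde} from a point $x$ with $x_2=y_2-w_K$ and
$|\widehat x-\widehat y|_\infty\leq L_k/4$. Then, with probability at least $c$,
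we have $Y_s\in P$ for all $s\in[1,1+S_k]$.
\end{lemme}

\begin{lemme}
\label{lem:count}
There is a constant $C$, depending only on $d$ and $\lambda$, such that, for all
$j\geq1$ and $t>0$,
\[
\bE\,\#\{P\text{ of level }j:\ Y([0,t])\cap N(P)\neq\emptyset\}
\leq C\,(1+t/L_j).
\]
\end{lemme}

\subsection{Proof of Theorem~\ref{th:plates}}

The idea is the following. If the particle rose at a positive speed, the plates
of level $k$ would hold it during a fraction of the time proportional to $p_k$.
This is impossible since $\sum_kp_k=\infty$.

Fix $K\geq1$. Let $\zeta=Y\cdot e_2$ and $\zeta_t^*=\max_{[0,t]}\zeta$, and let
$T_h$ be the hitting time of $h$ by $\zeta$. A height $h\in(\zeta_0,\zeta_t^*]$ is
{\em free} if there is no plate $P'$ of level at least $K$ such that $h\in J(P')$
and $Y([0,T_h])$ meets $N(P')$. Let $\mathcal H_t$ be the set of free heights. In
a fixed medium, the event $\{h\in\mathcal H_t\}$ is determined by the path up to
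time $T_h$.

\step{Step 1: Inserting a plate above a free height}

Let $h$ be free and $k\geq K$. We add to the configuration a plate $P$ of level
$k$, located at a point $y$ such that
\begin{equation}
\label{eq:insert}
y_2=h+w_K,\qquad|\widehat y-\widehat{Y}_{T_h}|_\infty\leq L_k/4 .
\end{equation}
We claim that $P$ is active, and that the solution of~\eqref{eq:sde} driven by
the same Brownian motion is unchanged up to time $T_h$.

Let $P'$ be a plate of the original configuration, of level $j$ and located at
$y'$, that meets $P$. There are three cases.
\begin{itemize}
\item Suppose that $j\geq k$. Then $y_2'<h+2w_j$ and $y_2'+w_j>h$, that is,
$h\in J(P')$. In addition,
$|\widehat y'-\widehat Y_{T_h}|_\infty\leq L_j+L_k+L_k/4$, so
$Y_{T_h}\in N(P')$. This contradicts the fact that $h$ is free. Hence $P$ is
active.
\item Suppose that $K\leq j<k$. The plate $P'$ contains points higher than $h$.
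If $Y$ had visited it by time $T_h$, it would also contain a point of height at
most $h$. We would then have $h\in J(P')$, which is again excluded.
\item Suppose that $j<K$. Then $P'$ is thinner than $w_K$, so it lies entirely
above the height $h$.
\end{itemize}
The plate $P$ also lies above $h$. Thus $Y([0,T_h])$ avoids all the plates where
$\phi$ has been changed. In particular the starting point $\phi^{-1}(0)$ is the
same, and the claim follows from pathwise uniqueness.

\step{Step 2: There are few free heights}

Let $k\geq k_1$ be such that $1+S_k\leq t$. Denote by $\Theta_k$ the time that
$Y$ spends in active plates of level $k$ during $[0,2t]$. We compute
$\bE\Theta_k$ by the Mecke formula~\eqref{eq:mecke}, writing the location of the
added plate as $(\widehat y,y_2)$ with $y_2=h+w_K$. On the event that $h$ is free
and that~\eqref{eq:insert} holds, we use Step~1, the strong Markov property at
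$T_h\leq t$, and Lemma~\ref{lem:trap}. Integrating in $\widehat y$ and then in
$h$, we obtain
\[
\bE\,\Theta_k\ \geq\ p_kL_k^{-d}\cdot c\,S_k\cdot(L_k/2)^{d-1}\,\bE|\mathcal H_t|
\ =\ c'\,p_k\,\bE|\mathcal H_t| ,
\]
where $c'>0$ is independent of $k$ and $t$. Active plates are disjoint, so
$\sum_k\Theta_k\leq2t$. Therefore
\begin{equation}
\label{eq:free}
\frac{\bE|\mathcal H_t|}{t}\leq
\frac2{c'}\Big(\sum_{k\geq k_1,\ 1+S_k\leq t}p_k\Big)^{-1}
\underset{t\to\infty}{\longrightarrow}0 .
\end{equation}

\step{Step 3: There are few other heights}

A height in $(\zeta_0,\zeta_t^*]$ that is not free belongs to $J(P')$, for some
plate $P'$ of level $j\geq K$ such that $Y([0,t])$ meets $N(P')$. By
Lemma~\ref{lem:count}, the levels with $L_j\leq t^{3/2}$ contribute a set whose
mean measure is at most
\begin{equation}
\label{eq:shadow}
\sum_{j\geq K,\ L_j\leq t^{3/2}}3w_j\,C\,(1+t/L_j)
\leq C\big(t^{3/4}+2^{-K/2}\,t\big),
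\end{equation}
with $C$ independent of $K$.

Consider now the levels with $L_j>t^{3/2}$. The drift being bounded, we have
$Y([0,t])\subset B(0,t^{5/4})$ with probability tending to one. On that event, a
plate that contributes is located at a point $y'$ with
$|\widehat y'|_\infty\leq5L_j$ and $|y_2'|\leq t^{5/4}+2w_j$. The mean number of
plates with these properties is at most
\[
C\sum_{L_j>t^{3/2}}\frac{t^{5/4}+w_j}{L_j}\leq Ct^{-1/4}.
\]
With probability tending to one, these levels thus contribute nothing.

\step{Step 4: Conclusion}

By~\eqref{eq:free}, \eqref{eq:shadow} and the Markov inequality, we have, for any
$\delta>0$,
\[
\limsup_{t\to\infty}\bP\big(\zeta_t^*-\zeta_0>\delta t\big)
\leq C\,2^{-K/2}/\delta .
\]
Since $K$ is arbitrary, $\zeta_t^*/t\to0$ in probability. We also have
$|Y_t|=O(t)$ almost surely, hence $X_t-Y_t=o(t)$ by Lemma~\ref{lem:def}. This
proves~\eqref{eq:blocked}. As $De\cdot e_2=b$, we deduce that
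$\Delta(\lambda)\geq b$.

It remains to estimate $\alpha$. We take
$\nu=\sum_{k\geq1}k^{-1}L_k^{-d}\,\delta_{4dL_k}$, so that $p_k=1/k$. Consider two
cubes of side $r$ at distance at least $r$, with $r$ large, and let $k$ be the
largest integer with $4dL_k\leq r/3$. The field built from the plates of level at
most $k$ has independent restrictions to the two cubes. It agrees with $A$ on both
of them, unless a plate of level $j>k$ comes within distance $r$ of one of them.
Hence
\[
\alpha(r)\leq C\sum_{j>k}\frac1j\,\frac{(L_j+r)^{d-1}(w_j+r)}{L_j^d}
\leq\frac Ck\leq\frac C{\log r}.
\]
Theorem~\ref{th:plates} is proved. \qed

\section{Technical proofs}
\label{sec:tech}

\subsection{Proof of Lemma~\ref{lem:trap}}

Write $w=w_k$ and $\beta(s)=\sqrt2\,(B_{1+s}-B_1)\cdot e_2$. We introduce the four
events
\begin{align*}
\mathcal A_1&=\big\{\sqrt2\,B_1\cdot e_2-w_K-2\lambda\in[1,2]\big\},\\
\mathcal A_2&=\big\{\beta(s)>-1-\lambda bs\ \text{ for all }s\geq0\big\},\\
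\mathcal A_3&=\big\{|\beta(s')-\beta(s)|<w/4+\lambda b(s'-s)\
\text{ for all }0\leq s<s'\leq S_k\big\},\\
\mathcal A_4&=\big\{\sqrt2\,|\widehat B_s|\leq L_k/16\
\text{ for all }s\leq1+S_k\big\}.
\end{align*}
The first two are independent, and their probabilities are positive and do not
depend on $k$. Indeed, that of $\mathcal A_2$ is $1-\exp(-\lambda b)$. The
probability of $\mathcal A_4$ tends to one as $k\to\infty$.

If $\mathcal A_3$ fails for some $s\in[i,i+1]$, with $i$ an integer, then either
$\beta$ oscillates by at least $w/8$ on $[i,i+1]$, or
$|\beta(i+1+r)-\beta(i+1)|\geq w/8+\lambda br$ for some $r\geq0$. The probability
that $\mathcal A_3$ fails is thus at most
\[
(1+S_k)\big(C\exp(-w^2/C)+2\exp(-\lambda bw/8)\big),
\]
which tends to zero because $S_k=w^2/(32\lambda)$. For $k$ large, the four events
therefore occur together with a probability bounded from below.

Suppose that they do. Up to time $1+S_k$, we have
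\[
|\widehat Y_s-\widehat x|\leq2\lambda(1+S_k)+L_k/16\leq L_k/4
\]
if $k$ is large. Hence $|\widehat Y_s-\widehat y|_\infty\leq L_k/2$, and
\eqref{eq:well} applies to the relative height $\xi(s)=Y_{1+s}\cdot e_2-y_2$. By
$\mathcal A_1$, we have $1\leq\xi(0)\leq2+4\lambda<w/4$. Assume that $\xi$ leaves
$(0,3w/4)$ for the first time at $s'\leq S_k$.
\begin{itemize}
\item If $\xi(s')=0$ and $\xi$ has not reached $w/4$, then
$0=\xi(0)+\beta(s')+\lambda bs'$. This contradicts $\mathcal A_2$.
\item If $\xi(s')=0$ and $s$ is the last visit to $w/4$ before $s'$, then
$-w/4=\beta(s')-\beta(s)+\lambda b(s'-s)$. This contradicts $\mathcal A_3$.
\item If $\xi(s')=3w/4$ and $s$ is the last visit to $w/2$ before $s'$, then
$w/4\leq\beta(s')-\beta(s)-\lambda b(s'-s)$. This also contradicts $\mathcal A_3$.
\end{itemize}
The particle thus stays in $P$ during $[1,1+S_k]$. \qed

\subsection{Proof of Lemma~\ref{lem:count}}

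If $Y([0,t])$ avoids $N(P)$, then adding $P$ to the configuration does not change
this piece of path. By~\eqref{eq:mecke}, the quantity to be estimated is at most
\[
p_jL_j^{-d}\ \bE\,\big|Y([0,t])+(-4L_j,4L_j)^d\big| .
\]
We cover $[0,t]$ by $\lceil t/L_j\rceil$ intervals of length $L_j$. On each of
them, the diameter of the path is at most $2\lambda L_j$ plus $\sqrt2$ times the
diameter of the Brownian path. Its moment of order $d$ is thus at most $CL_j^d$.
The above mean volume is then at most $CL_j^d(1+t/L_j)$, and $p_j\leq1$. \qed

\section{Validity of the Einstein relation}
\label{sec:valid}

Throughout this section, $\lambda\leq1$ and $X$ stands for the rescaled process
$\lambda X_{t/\lambda^2}$. Its generator is~\eqref{eq:gen} with a force of
intensity one, and with the coefficients $A(\cdot/\lambda)$ and
$m(\cdot/\lambda)$. In these variables,
\[
\Delta(\lambda)=\limsup_{t\to\infty}\bE\,|X_t/t-De| .
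\]
The constants $c$ and $C$ depend neither on $\lambda$ nor on $\omega$.

\subsection{Some technical ingredients}

For $z\in\ZZ^d$, let $Q_z=z+[0,1)^d$ and $Q_z^+=z+(-1,2)^d$, and let $\tau_z$ be
the exit time from $Q_z^+$. The proof of the following bounds is postponed to
Section~\ref{sec:apriori}.

\begin{lemme}
\label{lem:apriori}
We have $E_x\tau_z^2\leq C$ for $x\in Q_z^+$, and $E_x\tau_z\geq c_0>0$ for
$x\in Q_z$. For any ball $\mathcal B$ of radius $R\geq1$ and any $x\in\RR^d$,
\begin{equation}
\label{eq:occ}
E_x\int_0^\infty\mathbf 1_{\mathcal B}(X_t)\,dt\leq CR .
\end{equation}
\end{lemme}

We sample $X$ along stopping times. Set $\sigma_0=0$ and $Z_i=X_{\sigma_i}$. Let
$z_i$ be such that $Z_i\in Q_{z_i}$, and let $\sigma_{i+1}$ be the first exit time
from $Q_{z_i}^+$ after $\sigma_i$. Then $(Z_i)$ is a Markov chain with
$|Z_{i+1}-Z_i|_\infty\leq2$. Each step lasts at least $c_0$ on average, and is
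spent within distance $2\sqrt d$ of its starting point. We thus deduce
from~\eqref{eq:occ} that
\begin{equation}
\label{eq:visits}
E_x\,\#\{i\geq0:\ Z_i\in\mathcal B\}\leq CR
\qquad\text{for any ball $\mathcal B$ of radius $R\geq1$.}
\end{equation}
The defect of the Einstein relation over one step is measured by
\[
u(x)=E_x\big[Z_1-x-\sigma_1De\big],\qquad f=|u|,\qquad f_z=\sup_{Q_z}f .
\]
The variables $f_z$ are bounded by $C$ and identically distributed, and $f_z$
depends only on the coefficients in $Q_z^+$.

\begin{lemme}
\label{lem:cell}
Almost surely, $f_0\to0$ as $\lambda\to0$.
\end{lemme}

\begin{proof}
Fix $1\leq i\leq d$. The function
$v^\lambda(x)=e_i\cdot E_x[X_{\tau_0}-\tau_0De]$ solves
\[
\dive\big[A(\cdot/\lambda)\nabla v^\lambda\big]
+e\cdot A(\cdot/\lambda)\nabla v^\lambda=m(\cdot/\lambda)\,(De)_i
\ \text{ in }Q_0^+,\qquad v^\lambda=x_i\ \text{ on }\partial Q_0^+ .
\]
After multiplication by $\exp(e\cdot x)$, this is a uniformly elliptic equation in
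divergence form. Hence $v^\lambda$ is bounded in $H^1(Q_0^+)$. By the De
Giorgi--Nash estimate~\cite[Theorem~8.24]{GT}, it is also bounded in a H\"older
space on $\overline{Q_0}$. Let $v$ be a limit point. By~\eqref{eq:flux} and the
ergodic theorem for $m$,
\[
\dive[A^\star\nabla v]+e\cdot A^\star\nabla v=\EE(m)\,(De)_i=(A^\star e)_i ,
\qquad v=x_i\ \text{ on }\partial Q_0^+ .
\]
The unique solution of this problem is $v=x_i$. Thus $u\cdot e_i=v^\lambda-x_i$
tends to zero uniformly on $Q_0$.
\end{proof}

\begin{lemme}
\label{lem:reduce}
We have
$\displaystyle\Delta(\lambda)\leq
C\limsup_{n\to\infty}\frac1n\,\bE\sum_{i<n}f(Z_i)$.
\end{lemme}

\begin{proof}
Fix the medium and $t\geq1$, and let $\mathsf n=\min\{i:\sigma_i\geq t\}$. The
Markov property at time $t$ and Lemma~\ref{lem:apriori} give
$E_x\sigma_{\mathsf n}\leq t+C$. Since each step lasts at least $c_0$ on average,
we get $E_x\mathsf n\leq Ct$ for every $x$. The sequence
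\[
Z_n-\sigma_nDe-\sum_{i<n}u(Z_i)
\]
is a martingale whose increments have bounded conditional variances. Stopping it
at $\mathsf n$, and using $|X_t-Z_{\mathsf n}|\leq C$, we find
\[
E_0|X_t-tDe|\leq C\sqrt t+E_0\sum_{i<\mathsf n}f(Z_i).
\]
Let $n=\lceil2t/c_0\rceil$. The time $\sigma_n$ is at least $c_0n$ plus a centered
variable of variance at most $Cn$. Hence
$P_0(\mathsf n>n)=P_0(\sigma_n<t)\leq C/t$. The Markov property at $\sigma_n$ then
yields $E_0(\mathsf n-n)_+\leq Ct\,P_0(\mathsf n>n)\leq C$. We may thus replace
$\mathsf n$ by $n$ in the above sum. It remains to average over the medium and to
divide by $t$.
\end{proof}

Lemma~\ref{lem:cell} shows that $f$ is small at most places. What remains to be
excluded is that the particle seeks out the other places, as it does in
Section~\ref{sec:counter}.

\subsection{Proof of Theorem~\ref{th:mix}}

Fix $p\in(d,\kappa)$. Let $M\geq2$ be an integer, to be chosen below, and let
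$\ell_k=M^k$. For $k\geq0$ and $y\in\ZZ^d$, we set
\[
G_{k,y}=\sup_{x\in\ell_kQ_y}\ \frac1{\ell_k}\,E_x\sum_{i<\ell_k}f(Z_i).
\]
These variables are bounded by $C$, their law does not depend on $y$, and
$G_{0,y}=f_y$. Moreover, $G_{k,y}$ depends only on the coefficients in the cube of
side $5\ell_k$ concentric with $\ell_kQ_y$. When $|y-y'|_\infty\geq10$, the mixing
coefficient between $G_{k,y}$ and $G_{k,y'}$ is therefore at most
\[
\alpha_k:=C_0\big(\log(5\ell_k/\lambda)\big)^{-\kappa}.
\]

\step{Step 1: A recursion in a fixed medium}

Let $\rho\geq0$ and $I=\{y\in\ZZ^d:\ |y|_\infty\leq3M\}$. Set
$\xi_y=(G_{k,y}-\rho)_+$, and
\[
\xi^*=\max_{y\in I}\xi_y,\qquad
\xi^{**}=\max\big\{\min(\xi_y,\xi_{y'}):\ y,y'\in I,\ |y-y'|_\infty\geq10\big\}.
\]
We claim that, for a constant $C_1$ independent of $M$,
\begin{equation}
\label{eq:rec}
G_{k+1,0}\leq\rho+\xi^{**}+\frac{C_1}M\,\xi^* .
\end{equation}
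Start the chain in $\ell_{k+1}Q_0$, and divide its first $\ell_{k+1}$ steps into
$M$ blocks of $\ell_k$ steps. Each block starts in a cube $\ell_kQ_y$ with
$y\in I$. Its conditional mean contribution to $\sum f(Z_i)$ is then at most
$\ell_k(\rho+\xi_y)$.

Let $y^*$ achieve the maximum $\xi^*$. If $|y-y^*|_\infty\geq10$, then
$\xi_y\leq\xi^{**}$. Otherwise, all the $\ell_k$ steps of the block lie in a fixed
ball of radius $C\ell_k$ around $\ell_ky^*$. By~\eqref{eq:visits}, the mean number
of blocks of this second kind is at most $C_1$. This proves~\eqref{eq:rec}.

\step{Step 2: A contraction in $L^p(\Omega)$}

Since $p>d$ and $|I|\leq(7M)^d$, we can choose $M$ such that
$C_1|I|^{1/p}/M\leq1/4$. Let $\Gamma=4|I|^{2/p}$. We define recursively
\[
\rho_0=0,\qquad\eps_k=\big\|(G_{k,0}-\rho_k)_+\big\|_{L^p(\Omega)},\qquad
\rho_{k+1}=\rho_k+\Gamma\eps_k .
\]
We use~\eqref{eq:rec} with $\rho=\rho_k$. As
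$\|\xi^*\|_{L^p}\leq|I|^{1/p}\eps_k$, we obtain
\[
\eps_{k+1}\leq\big\|(\xi^{**}-\Gamma\eps_k)_+\big\|_{L^p}+\eps_k/4 .
\]
The Markov inequality gives $\PP(\xi_y>\Gamma\eps_k)\leq\Gamma^{-p}$. Hence, for
$s>0$ and $|y-y'|_\infty\geq10$,
\[
\PP\big(\min(\xi_y,\xi_{y'})>\Gamma\eps_k+s\big)
\leq\Gamma^{-p}\,\PP(\xi_{y'}>s)+\alpha_k ,
\]
and the left-hand side vanishes for $s\geq C$. We integrate against
$ps^{p-1}ds$ and sum over the pairs $(y,y')$, which yields
\[
\EE\,(\xi^{**}-\Gamma\eps_k)_+^p\leq
|I|^2\big(\Gamma^{-p}\eps_k^p+C\alpha_k\big).
\]
By the choice of $\Gamma$, we conclude that
\begin{equation}
\label{eq:contr}
\eps_{k+1}\leq\tfrac12\,\eps_k+C\alpha_k^{1/p}.
\end{equation}

\step{Step 3: Conclusion}

Summing~\eqref{eq:contr}, we get
\[
\sum_{k\geq0}\eps_k\leq2\|f_0\|_{L^p}
+C\sum_{k\geq0}\big(\log(5M^k/\lambda)\big)^{-\kappa/p}=:\delta(\lambda).
\]
By Lemma~\ref{lem:cell} and the fact that $\kappa>p$, we have
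$\delta(\lambda)\to0$ as $\lambda\to0$. For $\ell_k\leq n<\ell_{k+1}$,
\[
\frac1n\,\bE\sum_{i<n}f(Z_i)\leq M\,\EE\,G_{k+1,0}
\leq M(\rho_{k+1}+\eps_{k+1})\leq M(\Gamma+1)\,\delta(\lambda).
\]
Lemma~\ref{lem:reduce} completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:poisson}}

After rescaling, the inclusions are balls of radius $r=\lambda R$, with intensity
$\lambda^{-d}\,dy\,\nu(dR)$. We call a ball {\em large} if $r>1$, and {\em small}
otherwise. Let
\[
\delta'(\lambda)=\int_{R>1/\lambda}R^d\,\nu(dR),
\]
which tends to zero with $\lambda$. The event $\mathcal N_z$ that no large ball
meets $Q_z^+$ has probability at least $1-C\delta'(\lambda)$. On $\mathcal N_z$,
the variable $f_z$ is equal to a function $\bar f_z\in[0,C]$ of the small balls
that meet $Q_z^+$. We have $\EE\bar f_z\leq\EE f_0+C\delta'(\lambda)$. For
$\mathcal B=B(y,r)$, write $\mathcal B^+=B(y,r+3\sqrt d)$. Then
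\begin{equation}
\label{eq:split}
f(Z_i)\leq\bar f_{z_i}
+C\sum_{\mathcal B\text{ large}}\mathbf 1_{\mathcal B^+}(Z_i).
\end{equation}

\step{Step 1: The large balls}

Until the chain enters $\mathcal B^+$, its law does not depend on the presence of
$\mathcal B$. After it has entered, the mean number of indices $i<n$ with
$Z_i\in\mathcal B^+$ is at most $C\min(r,n)$, by~\eqref{eq:visits}. The steps being
bounded, the set of centers $y$ such that $\mathcal B^+$ contains one of
$Z_0,\dots,Z_{n-1}$ has volume at most $Cr^d(1+n/r)$. The Mecke formula thus gives
\[
\bE\sum_{i<n}\sum_{\mathcal B\text{ large}}\mathbf 1_{\mathcal B^+}(Z_i)
\leq C\int_{r>1}\min(r,n)\Big(1+\frac nr\Big)\,r^d\lambda^{-d}\,\nu(dR)
\leq Cn\,\delta'(\lambda).
\]

\step{Step 2: The small balls}

Let $i_z$ be the first index such that $|Z_i-z|\leq4\sqrt d+3$. The steps made
before $i_z$ use no coefficient inside the small balls that meet $Q_z^+$. The
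probability $P_0(i_z<n)$ is therefore a function of the other Poisson points, and
it is independent of $\bar f_z$. Using~\eqref{eq:visits} after the index $i_z$, we
obtain
\[
\bE\sum_{i<n}\bar f_{z_i}\leq C\sum_z\EE\big[\bar f_z\,P_0(i_z<n)\big]
=C\,\EE\bar f_0\sum_z\bP(i_z<n)\leq Cn\,\EE\bar f_0 .
\]
Inserting both steps in~\eqref{eq:split} and using Lemma~\ref{lem:reduce}, we find
that $\Delta(\lambda)\leq C(\EE f_0+\delta'(\lambda))$. This tends to zero by
Lemma~\ref{lem:cell}. \qed

\subsection{Proof of Lemma~\ref{lem:apriori}}
\label{sec:apriori}

We write $A$, $m$ and $\mathcal L$ for the rescaled coefficients and generator.
Only the bounds~\eqref{eq:ell} are used, so we may assume that $z=0$.

The function $h(x)=E_x\tau_0$ vanishes on $\partial Q_0^+$ and solves
\[
-\dive\big[\exp(e\cdot x)A\nabla h\big]=m\exp(e\cdot x)\quad\text{in }Q_0^+ .
\]
The global bound for weak solutions~\cite[Theorem~8.16]{GT} gives $h\leq C$, and
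the Markov property then gives $E_x\tau_0^2\leq2(\sup h)^2$. Testing the equation
with a fixed cutoff function, we find $\|\nabla h\|_{L^2}\geq c$. Testing it with
$h$, we deduce that $\int h\geq c$. Since $h\leq C$, half of this integral is
carried by a fixed compact subset of $Q_0^+$. The weak Harnack
inequality~\cite[Theorem~8.18]{GT} then shows that $h\geq c_0$ on $Q_0$.

We turn to~\eqref{eq:occ}. For $v\in C_c^\infty(\RR^d)$, an integration by parts
gives
\[
\int v^2\exp(e\cdot x)=-2\int v\,(e\cdot\nabla v)\exp(e\cdot x),
\quad\text{hence}\quad
\int v^2\exp(e\cdot x)\leq4\int|\nabla v|^2\exp(e\cdot x).
\]
Let $\mu=m\exp(e\cdot x)\,dx$ and $\gamma=1/(8\Lambda^2)$. The above inequality
shows that $-\mathcal L\geq2\gamma$ on $L^2(\mu)$. The function
\[
V(x)=E_x\int_0^\infty\exp(\gamma t)\,\mathbf 1_{\mathcal B}(X_t)\,dt
\]
therefore satisfies $\|V\|_{L^2(\mu)}\leq\gamma^{-1}\mu(\mathcal B)^{1/2}$, and it
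solves $-\mathcal LV=\gamma V+\mathbf 1_{\mathcal B}$. For
$x\in\overline{\mathcal B}$, the local bound~\cite[Theorem~8.17]{GT} yields
\[
V(x)\leq C\big(1+\|V\|_{L^2(B(x,1))}\big)
\leq C\Big(1+\big(\exp(-e\cdot x)\,\mu(\mathcal B)\big)^{1/2}\Big)
\leq C\exp(CR).
\]
This holds at every such point, because $V$ is lower semicontinuous. For any
$T>0$, the left-hand side of~\eqref{eq:occ} is at most $T+\exp(-\gamma T)V(x)$.
Taking for $T$ a large multiple of $R$, we obtain~\eqref{eq:occ} for
$x\in\overline{\mathcal B}$. The general case follows from the strong Markov
property at the hitting time of $\overline{\mathcal B}$. \qed

\end{document}
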